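\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\id}{\mathrm{id}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\act}{\triangleright}
\newcommand{\Cr}{C^*_r(\Gamma)}
\newcommand{\li}{\ell^\infty(\Gamma)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

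\title[$C^*$-simplicity for discrete quantum groups]{Topological freeness and $C^*$-simplicity for unimodular discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Discrete quantum group; $C^*$-simplicity; Furstenberg boundary; topological freeness; Powers averaging property}

\begin{document}

\begin{abstract}
We characterize the unimodular discrete quantum groups $\Gamma$ whose reduced $C^*$-algebra is simple. We introduce topological freeness for minimal actions of $\Gamma$, and prove that $\Cr$ is simple if and only if $\Gamma$ acts topologically freely on its Furstenberg boundary, if and only if $\Gamma$ has the Powers averaging property. For ordinary groups these are theorems of Kalantar--Kennedy, Haagerup and Kennedy.

As an application we show that every minimal action of such a $C^*$-simple quantum group on a unital $C^*$-algebra has a simple reduced crossed product. We also treat traces on crossed products and stationary states.
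\end{abstract}

\maketitle

\section{Introduction}

A discrete group is called \emph{$C^*$-simple} if its reduced $C^*$-algebra is simple. The study of this property began with Powers \cite{Powers}, who established it for the free group on two generators by averaging over conjugates. Forty years later Kalantar and Kennedy \cite{KK} proved that a group is $C^*$-simple if and only if it acts topologically freely on its Furstenberg boundary. Much of the present theory rests on the necessity part of their theorem. Haagerup \cite{Haagerup} and Kennedy \cite{Kennedy} deduced from it that the averaging argument of Powers works in every $C^*$-simple group. Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO} used it to show that all minimal actions of such groups have simple reduced crossed products, which answered a question of de la Harpe and Skandalis \cite{HS}; see also \cite{BK}.

Many discrete quantum groups are $C^*$-simple as well. Examples include the duals of free unitary quantum groups \cite{Banica}, and of large families of free orthogonal quantum groups \cite{VV} and quantum automorphism groups \cite{Brannan}. Kalantar, Kasprzak, Skalski and Vergnioux \cite{KKSV} constructed the Furstenberg boundary of an arbitrary discrete quantum group and related it to uniqueness of the trace. Anderson-Sackaney and Vergnioux \cite{ASV} then introduced a quantum Powers averaging property and a strong faithfulness condition for boundary actions, and showed that each of them implies $C^*$-simplicity. These criteria are sufficient conditions. As far as we know, it has remained open whether $C^*$-simplicity of a quantum group is equivalent to some form of freeness of the boundary action, and whether in the unimodular case it forces the averaging property.

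There are two obstacles. Firstly, the boundary is a noncommutative $C^*$-algebra. It has no points, so the amenable stabilizers and quasi-regular representations of the classical proof are not available. Secondly, the most obvious definition of freeness is unsuitable. An action on a $C^*$-algebra $A$ consists of $*$-homomorphisms $\alpha_U:A\to M_n(A)$ indexed by corepresentations $U$. We call an intertwiner from $\id_A$ to $\alpha_U$ a \emph{loop} with label $U$. An action of a group on a compact space is topologically free exactly when all loops with non-trivial labels vanish. For a quantum group which is not a group, even the action by translations has non-zero loops of this kind (Example~\ref{ex:regular}).

We therefore allow loops. We call a minimal action \emph{topologically free} if there is a state which annihilates the entries of all loops with non-trivial irreducible labels, and we define \emph{free representations} in the same way (Definition~\ref{def:free}). For minimal actions of groups on compact spaces this is the usual topological freeness. With this notion we settle both questions for all unimodular discrete quantum groups. Below $h$ is the Haar trace and $\lambda$ is the regular representation.

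\begin{thm}\label{thm:main}
Let $\Gamma$ be a unimodular discrete quantum group with Furstenberg boundary $F=C(\partial_F\Gamma)$. The following conditions are equivalent:
\begin{enumerate}
\item $\Cr$ is simple;
\item the action of $\Gamma$ on $F$ is topologically free;
\item some $\Gamma$-boundary has a free representation;
\item $h(\cdot)1$ is the only equivariant unital completely positive map $\Cr\to F$;
\item $\Gamma$ has the Powers averaging property, i.e. for every $b\in\Cr$ and $\delta>0$ there is a unitary corepresentation $U=(u_{ij})$ with
$$
\Big\|\sum_k\lambda(u_{1k})\,b\,\lambda(u_{1k})^*-h(b)1\Big\|<\delta;
$$
\item $A\rtimes_r\Gamma$ is simple for every minimal action of $\Gamma$ on a unital $C^*$-algebra $A$;
\item $F\rtimes_r\Gamma$ is simple.
\end{enumerate}
\end{thm}

No exactness assumption is needed. Unimodularity is used in an essential way, and we do not settle the non-unimodular case (Remark~\ref{rem:unimodular}).

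The main implication is (1)$\Rightarrow$(2). We construct a representation of $\Cr$ in which right multiplication by a loop is expressed through left multiplications and the corepresentation that labels the loop (Proposition~\ref{prop:subspace}). It replaces the quasi-regular representation of a stabilizer. The construction combines Day's convexity argument \cite{Day} with the Powers--St{\o}rmer inequality \cite{PS}, as in the proof that amenable discrete Kac algebras have coamenable duals \cite{Ruan}. What is new is that the loops carry a positive operator, the \emph{twist}, which is invisible for groups and whose square root enters the relation. The implications (3)$\Rightarrow$(4)$\Rightarrow$(5)$\Rightarrow$(1) and (7)$\Rightarrow$(1) adapt known arguments from \cite{BKKO,Haagerup,Kennedy,ASV}. For (1)$\Rightarrow$(6) the classical proof uses the diagonal action on $A\otimes F$, which does not exist in general. We use instead the boundary of the quantum group with the flipped comultiplication.

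Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:loops} we introduce loops, freeness and the twist. Sections~\ref{sec:sufficient} and~\ref{sec:necessary} show, respectively, that freeness is sufficient and that it is necessary for $C^*$-simplicity. In Section~\ref{sec:applications} we study crossed products, complete the proof of Theorem~\ref{thm:main}, and discuss stationary states.

\section{Preliminaries}\label{sec:prelim}

Our reference for quantum groups is \cite{NT}. All $C^*$-algebras, $*$-homomorphisms and representations are unital, and ideals are closed and two-sided. Linear maps are applied to columns and matrices entrywise. We abbreviate ``unital completely positive'' to ucp.

\subsection{Discrete quantum groups and their actions}

A discrete quantum group $\Gamma$ is given by the Hopf $*$-algebra $(\OO,\Delta,\varepsilon,S)$ of matrix coefficients of its compact dual. We write $\Delta(x)=x_{(1)}\otimes x_{(2)}$ and denote the Haar state by $h$. By a \emph{corepresentation} we always mean a unitary matrix $U=(u_{ij})\in M_n(\OO)$ with $\Delta(u_{ij})=\sum_k u_{ik}\otimes u_{kj}$. Then $S(u_{ij})=u_{ji}^*$, and we write $n_U=n$. We fix a set $\Irr$ of representatives of the irreducible corepresentations. Their entries form a basis of $\OO$.

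\emph{Throughout the paper $\Gamma$ is unimodular.} This means that $h$ is a trace. Equivalently $S^2=\id$, or $\overline U=(u_{ij}^*)$ is unitary for every corepresentation $U$. Thus
\begin{equation}\label{eq:unitary}
\sum_k u_{ik}u_{jk}^*=\sum_k u_{ki}^*u_{kj}=\sum_k u_{ik}^*u_{jk}=\sum_k u_{ki}u_{kj}^*=\delta_{ij}1.
\end{equation}

A \emph{$\Gamma$-algebra} is a $C^*$-algebra $A$ with a left $\OO$-module structure $\act$ such that
$$
\alpha_U:A\to M_n(A),\qquad \alpha_U(a):=(u_{ij}\act a)_{i,j},
$$
is a $*$-homomorphism for every corepresentation $U$. In particular,
\begin{equation}\label{eq:leibniz}
x\act(ab)=(x_{(1)}\act a)(x_{(2)}\act b).
\end{equation}
Up to the choice between left and right, this is the usual notion of an action of $\Gamma$, cf. \cite{NY}. The action is \emph{minimal} if $A$ has no non-trivial invariant ideals. A \emph{$\Gamma$-map} is an $\OO$-linear ucp map between $\Gamma$-algebras.

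Every $*$-homomorphism $\varrho:\OO\to A$ defines an \emph{adjoint action}
$$
x\act a:=\varrho(x_{(1)})\,a\,\varrho(S(x_{(2)})),\qquad\text{so that}\qquad \alpha_U(a)=\varrho(U)(1\otimes a)\varrho(U)^*.
$$
All ideals of $A$ are invariant under it. Since $S^2=\id$, so are all tracial states: $\tau(x\act a)=\varepsilon(x)\tau(a)$.

\subsection{The regular representation}

We view $\li=\prod_{V\in\Irr}M_{n_V}(\C)$ as the space of linear functionals $a$ on $\OO$ for which the matrices $a(V)=(a(v_{kl}))_{k,l}$ are uniformly bounded. It is a $\Gamma$-algebra under the translation action $(x\act a)(y):=a(yx)$. It carries the trace
$$
\Tr(a):=\sum_{V\in\Irr}n_V\sum_k a(v_{kk}).
$$
We let $\ell^1(\Gamma)\subseteq\ell^2(\Gamma)\subseteq\li$ be the corresponding $L^p$-spaces and put $H:=\ell^2(\Gamma)$. For $a\in\li$ we denote by $L(a),R(a)\in\B(H)$ the operators of left and right multiplication by $a$.

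For $y\in\OO$ put $\widehat y:=h(\,\cdot\,y)$. If $y=v_{pq}^*$ with $V\in\Irr$, then by the orthogonality relations $\widehat y$ is $n_V^{-1}$ times the matrix unit $e_{pq}$ in the block $V$. Hence $y\mapsto\widehat y$ maps $\OO$ onto the finitely supported elements of $\li$, and
$$
\|\widehat y\|_2^2=h(y^*y),\qquad \Tr(\widehat y)=\varepsilon(y),\qquad x\act\widehat y=\widehat{xy}.
$$
It follows that $\lambda(x)\xi:=x\act\xi$, $\xi\in H$, is the GNS representation of $h$. The norm closure of $\lambda(\OO)$ is $\Cr$, and $h$ extends to a faithful trace on it. We equip $\Cr\subseteq\B(H)$ with the adjoint action. By \eqref{eq:leibniz} and $S^2=\id$,
\begin{equation}\label{eq:LR}
\begin{split}
L(x\act a)&=\lambda(x_{(1)})L(a)\lambda(S(x_{(2)})),\\
R(x\act a)&=\lambda(x_{(2)})R(a)\lambda(S(x_{(1)})).
\end{split}
\end{equation}
In particular, $L$ is a $\Gamma$-map.

We have $(x\act a)b=x_{(1)}\act\big(a\,(S(x_{(2)})\act b)\big)$, and $\Tr$ is invariant on finitely supported elements. Therefore
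\begin{equation}\label{eq:parts}
\Tr\big((x\act a)\,b\big)=\Tr\big(a\,(S(x)\act b)\big)
\end{equation}
for $a\in\li$ and finitely supported $b$. By duality $\OO$ acts on $\ell^1(\Gamma)$ by bounded operators, and \eqref{eq:parts} holds for all $b\in\ell^1(\Gamma)$.

A state $\phi$ on a $\Gamma$-algebra $A$ gives a $\Gamma$-map $P_\phi:A\to\li$, the \emph{Poisson transform}, by the formula $P_\phi(a)(y):=\phi(y\act a)$.

\subsection{Reduced crossed products}\label{sub:crossed}

Let $A\subseteq\B(K)$ be a $\Gamma$-algebra. We identify $a\in A$ with the operator
$$
(L\otimes\id)\big((\alpha_V(a))_{V\in\Irr}\big)\in\B(H\otimes K),
$$
and we write $\lambda(x)$ for $\lambda(x)\otimes1$. The adjoint action on $\B(H\otimes K)$ restricts to the given action on $A$. The \emph{reduced crossed product} $A\rtimes_r\Gamma$ is the closed linear span of the operators $a\lambda(x)$. The formula $E(a\lambda(x))=h(x)a$ defines a faithful conditional expectation $E:A\rtimes_r\Gamma\to A$. It is a $\Gamma$-map, by \eqref{eq:leibniz} and invariance of $h$. Note that $A$ commutes with $R(\li)\otimes1$.

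\subsection{Boundaries}

A $\Gamma$-algebra $A$ is a \emph{$\Gamma$-boundary} if every $\Gamma$-map defined on $A$ is completely isometric. Boundaries are minimal. We need the following result of \cite[Section 4]{KKSV}, which for groups goes back to Hamana \cite{Hamana}.

\begin{thm}
There is a $\Gamma$-boundary $F=C(\partial_F\Gamma)$, the \emph{Furstenberg boundary}, which is
\begin{itemize}
\item[(i)] \emph{injective}: if $A\subseteq B$ is an inclusion of $\Gamma$-algebras, then every $\Gamma$-map $A\to F$ extends to a $\Gamma$-map $B\to F$;
\item[(ii)] \emph{rigid}: the identity is the only $\Gamma$-map $F\to F$.
\end{itemize}
\end{thm}

Taking $A=\C1$ in (i), we see that every non-zero $\Gamma$-algebra admits a $\Gamma$-map into $F$. We fix $\Gamma$-maps
$$
\iota:F\to\li\qquad\text{and}\qquad Q:\li\to F,
$$
where $\iota$ is any Poisson transform.

\begin{lem}\label{lem:domain}
Let $\kappa:F\to B$ and $\Phi:B\to F$ be $\Gamma$-maps. Then $\Phi\circ\kappa=\id$, and
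$$
\Phi(\kappa(a)b)=a\Phi(b),\qquad \Phi(b\kappa(a))=\Phi(b)a\qquad\text{for all }a\in F,\ b\in B.
$$
\end{lem}

\begin{proof}
The first claim is rigidity. By the Schwarz inequality,
$$
a^*a\le\Phi(\kappa(a)^*\kappa(a))\le\Phi(\kappa(a^*a))=a^*a
$$
for every $a\in F$. Hence $\kappa(F)$ lies in the multiplicative domain of $\Phi$.
\end{proof}

In particular, $F$ is a retract of $\li$, and so it is an injective $C^*$-algebra.

\section{Loops and freeness conditions}\label{sec:loops}

In this section $A$ is an arbitrary $\Gamma$-algebra. We first define freeness and then establish the algebraic properties of loops that are used in Section~\ref{sec:necessary}.

\begin{defn}
Let $\pi:A\to B$ be a $*$-homomorphism into a $C^*$-algebra, and let $U$ be a corepresentation of dimension $n$. A \emph{loop at $\pi$ with label $U$} is a column $\zeta\in B^n$ such that
$$
\pi(\alpha_U(a))\,\zeta=\zeta\,\pi(a)\qquad\text{for all }a\in A.
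$$
Loops at $\id_A$ are called \emph{loops in $A$}. We denote the space of loops in $A$ with label $U$ by $\LL_U(A)$.
\end{defn}

\begin{defn}\label{def:free}
A $*$-homomorphism $\pi:A\to B$ is \emph{free} if there is a state $\nu$ on $B$ such that $\nu(\zeta)=0$ for every loop $\zeta$ at $\pi$ whose label is non-trivial and irreducible. If $B=\B(K)$, we speak of a \emph{free representation}. If $\pi=\id_A$, we call $\nu$ a \emph{free state}. A minimal action on $A$ is \emph{topologically free} if $A$ has a free state.
\end{defn}

\begin{ex}
Let $\Gamma$ be an ordinary group acting minimally on a compact space $X$. The loops in $C(X)$ with label $g\in\Gamma$ are the functions that vanish outside $\Fix(g)$. The union of the interiors of the sets $\Fix(g)$, $g\ne e$, is open and invariant. If it is empty, then every state is free. Otherwise finitely many of these interiors cover $X$, and no state is free. So we recover the usual notion of topological freeness. Evaluation at a point of $X$ is a free representation exactly when this point has trivial stabilizer.
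\end{ex}

\begin{ex}\label{ex:regular}
The loops in $\li$ with label $U$ are the bounded families of intertwiners $V\to V\otimes U$, $V\in\Irr$. If $\Gamma$ is not a group, then $n_V>1$ for some $V\in\Irr$, and $\overline V\otimes V$ contains a non-trivial irreducible $U$. By Frobenius reciprocity $\LL_U(\li)\neq0$. Nevertheless, the state $a\mapsto a(1)$ is free.
\end{ex}

For a column $f\in A^n$ we define its \emph{twist} $T_Uf\in A^n$ by
$$
(T_Uf)_j:=\sum_k u_{jk}\act f_k.
$$
By \eqref{eq:leibniz},
\begin{equation}\label{eq:twist}
\sum_k u_{jk}\act(af_k)=\big(\alpha_U(a)\,T_Uf\big)_j,\qquad a\in A,\ f\in A^n.
\end{equation}

\begin{lem}\label{lem:twist}
The space $\LL_U(A)$ is a Hilbert module over the centre of $A$, with inner product $\langle\eta,\zeta\rangle=\eta^*\zeta$. The twist restricts to a positive invertible adjointable operator on $\LL_U(A)$, and
\begin{equation}\label{eq:twistform}
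\langle\eta,T_U\zeta\rangle=\sum_k\zeta_k\eta_k^*,\qquad \eta,\zeta\in\LL_U(A).
\end{equation}
\end{lem}

\begin{proof}
Let $\eta,\zeta\in\LL_U(A)$ and $a\in A$. Taking adjoints in the loop relation gives $\eta^*\alpha_U(a)=a\eta^*$. Hence $a\eta^*\zeta=\eta^*\alpha_U(a)\zeta=\eta^*\zeta a$. As $\LL_U(A)$ is closed and stable under multiplication by central elements, the first claim follows.

In coordinates the loop relation reads $\sum_l(u_{il}\act a)\zeta_l=\zeta_ia$. We replace $a$ by $u_{ik}^*\act a$, sum over $i$ and use \eqref{eq:unitary}. This gives
$$
a\zeta_k=\sum_i\zeta_i\,(u_{ik}^*\act a).
$$
Therefore, by \eqref{eq:twist}, \eqref{eq:leibniz} and \eqref{eq:unitary},
$$
\big(\alpha_U(a)\,T_U\zeta\big)_j=\sum_k u_{jk}\act(a\zeta_k)=\sum_{i,k,l}(u_{jl}\act\zeta_i)(u_{lk}u_{ik}^*\act a)=(T_U\zeta)_j\,a.
$$
So $T_U\zeta$ is a loop. Next,
$$
\eta^*T_U\zeta=\sum_k\big(\eta^*\alpha_U(\zeta_k)\big)_k=\sum_k\zeta_k\eta_k^*.
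$$
This is \eqref{eq:twistform}, and it shows that $T_U$ is self-adjoint and positive. Finally, we have $\zeta_k=\sum_ju_{jk}^*\act(T_U\zeta)_j$, so $T_U$ is bounded below. By functional calculus, $0$ is not in its spectrum.
\end{proof}

From now on $T_U^{1/2}$ is the positive square root of $T_U$ on $\LL_U(A)$.

Next we describe how loops are conjugated. Let $V$ be a second corepresentation and let $W:=\overline V\otimes U\otimes V$, so that $w_{rjp,skq}=v_{rs}^*u_{jk}v_{pq}$. For $f,g\in A^n$ and $a\in A$ we put
$$
(f^V)_{rjp}:=v_{rp}^*\act f_j,\qquad D_U(a;g,f):=\alpha_U(a)g-fa.
$$

\begin{lem}\label{lem:conjugation}
For all $a\in A$ and $f,g\in A^n$ we have
\begin{align}
D_W(a;g^V,f^V)_{rjp}&=\sum_q v_{rq}^*\act D_U(v_{pq}\act a;g,f)_j,\label{eq:conj1}\\
D_U(v_{pq}\act a;g,f)_j&=\sum_r v_{rq}\act D_W(a;g^V,f^V)_{rjp}.\label{eq:conj2}
\end{align}
If $\zeta\in\LL_U(A)$, then $\zeta^V\in\LL_W(A)$ and $T_W^{1/2}(\zeta^V)=(T_U^{1/2}\zeta)^V$.
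\end{lem}

\begin{proof}
By \eqref{eq:leibniz}, the right-hand side of \eqref{eq:conj1} equals
$$
\sum_{s,k,q}(v_{rs}^*u_{jk}v_{pq}\act a)(v_{sq}^*\act g_k)-\sum_{s,q}(v_{rs}^*\act f_j)(v_{sq}^*v_{pq}\act a).
$$
The first sum is $(\alpha_W(a)g^V)_{rjp}$. By \eqref{eq:unitary}, the second is $(f^V)_{rjp}\,a$. This proves \eqref{eq:conj1}, and \eqref{eq:conj2} follows from it by \eqref{eq:unitary}. Taking $f=g=\zeta$ in \eqref{eq:conj1} shows that $\zeta^V$ is a loop. Moreover,
$$
(T_W\zeta^V)_{rjp}=\sum_{s,k,q}v_{rs}^*u_{jk}v_{pq}v_{sq}^*\act\zeta_k=v_{rp}^*\act(T_U\zeta)_j.
$$
Thus the bounded linear map $\zeta\mapsto\zeta^V$ intertwines $T_U$ and $T_W$. By polynomial approximation it intertwines their square roots.
\end{proof}

\section{Conditions sufficient for \texorpdfstring{$C^*$}{C*}-simplicity}\label{sec:sufficient}

Here we prove the implications (2)$\Rightarrow$(3)$\Rightarrow$(4)$\Rightarrow$(5)$\Rightarrow$(1) of Theorem~\ref{thm:main}.

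\begin{lem}\label{lem:23}
If the action on $F$ is topologically free, then every faithful representation of $F$ is free.
\end{lem}

\begin{proof}
Let $F\subseteq\B(K)$. Since $F$ is an injective $C^*$-algebra, there is a conditional expectation $\B(K)\to F$. It takes loops at the inclusion to loops in $F$ with the same label. Its composition with a free state on $F$ is the required state on $\B(K)$.
\end{proof}

\begin{prop}\label{prop:34}
If a $\Gamma$-boundary $A$ has a free representation, then $h(\cdot)1$ is the only $\Gamma$-map $\Cr\to F$.
\end{prop}

\begin{proof}
Let $\pi:A\to\B(K)$ be free, with a state $\nu$ as in Definition~\ref{def:free}. Let $\Phi:\Cr\to F$ be a $\Gamma$-map, and extend it to a $\Gamma$-map $\Phi:A\rtimes_r\Gamma\to F$. The restriction $\Phi|_A$ is unital and completely isometric. So by Arveson's extension theorem there is a ucp map $\Psi:F\to\B(K)$ with $\Psi\Phi|_A=\pi$. Then $A$ lies in the multiplicative domain of $\Psi\Phi$.

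We apply $\Psi\Phi$ to the relation $\alpha_U(a)\lambda(U)=\lambda(U)(1\otimes a)$. It shows that the columns of $\Psi\Phi(\lambda(U))$ are loops at $\pi$ with label $U$. Thus the state $\phi:=\nu\circ\Psi$ on $F$ satisfies $\phi(\Phi(\lambda(U)))=0$ for all non-trivial $U\in\Irr$. In other words, $\phi\circ\Phi=h$ on $\Cr$. By equivariance of $\Phi$ and invariance of $h$,
$$
P_\phi(\Phi(b))=P_h(b)=h(b)1,\qquad b\in\Cr.
$$
Since $F$ is a boundary, $P_\phi$ is injective. Hence $\Phi(b)=h(b)1$.
\end{proof}

Let $\PP\subseteq\OO$ be the set of entries $u_{11}$ of all corepresentations $U$. For $x=u_{11}$ and $b\in\Cr$ we have
$$
x\act b=\sum_k\lambda(u_{1k})\,b\,\lambda(u_{1k})^*.
$$
A finitely supported state on $\li$ is a vector state of some representation $a\mapsto a(U)$, and we may take this vector as the first element of the basis. So the finitely supported states are exactly the functionals $a\mapsto a(x)$ with $x\in\PP$. In particular, $\PP$ is convex. Using tensor products of corepresentations we see that it is closed under multiplication.

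\begin{prop}\label{prop:451}
If $h(\cdot)1$ is the only $\Gamma$-map $\Cr\to F$, then $\Gamma$ has the Powers averaging property. If $\Gamma$ has the Powers averaging property, then $\Cr$ is simple.
\end{prop}

\begin{proof}
Let $\omega$ be a state on $F$. Finitely supported states are weak$^*$ dense in the state space of $\li$. So there is a net $(x_i)$ in $\PP$ with $a(x_i)\to\omega(Q(a))$ for all $a\in\li$. For every state $\phi$ on $\Cr$ the hypothesis gives $Q\circ P_\phi=h(\cdot)1$, and therefore
$$
\phi(x_i\act b)=P_\phi(b)(x_i)\longrightarrow h(b),\qquad b\in\Cr.
$$
Thus $h(b)1$ lies in the weak closure of the convex set $\PP\act b$, and hence in its norm closure. This is the averaging property.

A non-zero ideal contains an element $b$ with $h(b)>0$, together with $\PP\act b$. If the averaging property holds, it thus contains an invertible element.
\end{proof}

\section{Conditions necessary for \texorpdfstring{$C^*$}{C*}-simplicity}\label{sec:necessary}

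This section is devoted to the following theorem.

\begin{thm}\label{thm:necessary}
If $\Cr$ is simple, then the action of $\Gamma$ on $F$ is topologically free.
\end{thm}

We prove it after three lemmas and a proposition. We write $\LL_U:=\LL_U(F)$ and fix a \emph{pure} state $\omega$ on $F$. A \emph{density} is a positive element $\rho\in\ell^1(\Gamma)$ with $\Tr(\rho)=1$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of columns and matrices over $\li$ refer to $\Tr$ tensored with the unnormalized matrix trace. Being equivariant, $\iota$ commutes with the operations $f\mapsto T_Uf$ and $f\mapsto f^V$.

\begin{lem}\label{lem:day}
There is a net of densities $(\rho_i)$ such that
\begin{itemize}
\item[(i)] $\Tr(\rho_ia)\to\omega(Q(a))$ for every $a\in\li$;
\item[(ii)] $\|\iota(\zeta)\rho_i-\alpha_U(\rho_i)\,\iota(T_U\zeta)\|_1\to0$ for every corepresentation $U$ and every $\zeta\in\LL_U$.
\end{itemize}
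\end{lem}

\begin{proof}
We start with any net of densities satisfying (i). Let $\zeta\in\LL_U$ and $f:=\iota(\zeta)$. For $a\in\li$, Lemma~\ref{lem:domain} and equivariance of $Q$ give
\begin{equation}\label{eq:Qzero}
Q\big(\alpha_U(a)f-fa\big)=\alpha_U(Q(a))\,\zeta-\zeta\,Q(a)=0.
\end{equation}
For a density $\rho$ put
$$
c_k(\rho):=\sum_l S(u_{kl})\act(f_l\rho)-\rho f_k\in\ell^1(\Gamma).
$$
By \eqref{eq:parts} we have $\Tr(a\,c_k(\rho))=\Tr\big(\rho\,(\alpha_U(a)f-fa)_k\big)$. So (i) and \eqref{eq:Qzero} imply that $c_k(\rho_i)\to0$ weakly in $\ell^1(\Gamma)$. By \eqref{eq:twist},
$$
\sum_k u_{jk}\act c_k(\rho)=\big(f\rho-\alpha_U(\rho)\,T_Uf\big)_j.
$$
Since $\OO$ acts boundedly on $\ell^1(\Gamma)$, the columns in (ii) converge weakly to zero.

Now fix finitely many loops and finitely many elements $a\in\li$. The corresponding columns in (ii) and the numbers $\Tr(\rho a)-\omega(Q(a))$ define an affine map from the set of densities to a Banach space. Its range is convex and has $0$ in its weak closure, hence in its norm closure. Letting the finite sets grow we obtain the required net.
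\end{proof}

The next lemma is a standard consequence of the Powers--St{\o}rmer inequality $\|r^{1/2}-s^{1/2}\|_2^2\le\|r-s\|_1$, see \cite{PS}. In our setting this inequality can be applied in each matrix block separately.

\begin{lem}\label{lem:PS}
Let $f\in\li^n$. Let $(\rho_i)$ and $(\sigma_i)$ be $\|\cdot\|_1$-bounded nets of positive elements of $\ell^1(\Gamma)$ and $M_n(\ell^1(\Gamma))$, respectively. If $\|f\rho_i-\sigma_if\|_1\to0$, then $\|f\rho_i^{1/2}-\sigma_i^{1/2}f\|_2\to0$.
\end{lem}

\begin{proof}
Consider in $M_{n+1}(\li)$ the elements
$$
r_i:=\begin{pmatrix}\rho_i&0\\0&\sigma_i\end{pmatrix},\qquad y:=\begin{pmatrix}0&-f^*\\f&0\end{pmatrix}.
$$
The elements $b$ with $\|[b,r_i]\|_1\to0$ form a norm closed unital algebra containing $y$. So this algebra contains the unitaries $e^{sy}$, $s\in\mathbb R$. The Powers--St{\o}rmer inequality, applied to $r_i$ and $e^{sy}r_ie^{-sy}$, gives $\|[e^{sy},r_i^{1/2}]\|_2\to0$. The elements $b$ with $\|[b,r_i^{1/2}]\|_2\to0$ form a norm closed subspace. Hence it contains $y=\lim_{s\to0}(e^{sy}-1)/s$.
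\end{proof}

We fix a net $(\rho_i)$ as in Lemma~\ref{lem:day} and consider the unit vectors $\xi_i:=\rho_i^{1/2}\in H$.

\begin{lem}\label{lem:half}
For every corepresentation $U$ and every $\zeta\in\LL_U$,
\begin{equation}\label{eq:half}
\big\|\alpha_U(\xi_i)\,\iota(T_U^{1/2}\zeta)-\iota(\zeta)\xi_i\big\|_2\longrightarrow0.
\end{equation}
\end{lem}

\begin{proof}
Write $T:=T_U$ and $n:=n_U$. The loops that satisfy \eqref{eq:half} form a linear subspace of $\LL_U$. Let
$$
N:=\{\zeta\in\LL_U:\omega(\langle\zeta,\zeta\rangle)=0\}.
$$
This subspace is invariant under all adjointable operators on $\LL_U$. These operators act boundedly on the quotient $\LL_U/N$, equipped with the inner product $\omega(\langle\cdot,\cdot\rangle)$.

\textbf{Claim 1.} If $\zeta\in N$, then $\|\iota(\zeta)\xi_i\|_2\to0$ and $\|\alpha_U(\xi_i)\,\iota(\zeta)\|_2\to0$.

Let $\eta\in\LL_U$ and $f:=\iota(\eta)$. By Lemmas~\ref{lem:day}(i) and~\ref{lem:domain},
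$$
\|f\xi_i\|_2^2=\Tr(\rho_if^*f)\longrightarrow\omega(\langle\eta,\eta\rangle).
$$
By \eqref{eq:twist}, the column $\alpha_U(\xi_i)\,\iota(T\eta)$ is the image of $(\xi_if_k)_k\in H^n$ under the unitary $\lambda(U)$. Using also \eqref{eq:twistform}, we get
$$
\|\alpha_U(\xi_i)\,\iota(T\eta)\|_2^2=\sum_k\Tr(\rho_if_kf_k^*)\longrightarrow\omega(\langle\eta,T\eta\rangle).
$$
The claim follows on taking $\eta=\zeta$ in the first formula and $\eta=T^{-1}\zeta$ in the second. In particular, \eqref{eq:half} holds on $N$.

\textbf{Claim 2.} The space $\LL_U/N$ is finite dimensional.

Let $\zeta^1,\dots,\zeta^d\in\LL_U$ be orthonormal modulo $N$. The GNS representation $\pi$ of $\omega$ is irreducible, so $\pi(z)=\omega(z)1$ for central $z\in F$. Hence the columns $\pi(\zeta^m)$ are isometries with orthogonal ranges, and $\sum_m\pi(\zeta^m)\pi(\zeta^m)^*\le1$. Adding the $n$ diagonal entries and using \eqref{eq:twistform}, we obtain
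$$
d\,\|T^{-1}\|^{-1}\le\sum_m\omega(\langle\zeta^m,T\zeta^m\rangle)=\sum_{m,k}\omega\big(\zeta_k^m(\zeta_k^m)^*\big)\le n.
$$
This proves the claim.

By Claim 2, $\LL_U/N$ is spanned by eigenvectors of $T$. So it remains to prove \eqref{eq:half} when $T\zeta-t\zeta\in N$ for some $t>0$. In this case also $T^{1/2}\zeta-t^{1/2}\zeta\in N$. We have $\alpha_U(\xi_i)=\alpha_U(\rho_i)^{1/2}$ and
$$
\|\alpha_U(\xi_i)\|_2^2=\sum_{j,k}\|\lambda(u_{jk})\xi_i\|_2^2=n.
$$
Thus H\"older's inequality and Claim 1 give $\|\alpha_U(\rho_i)\,\iota(T\zeta-t\zeta)\|_1\to0$. Together with Lemma~\ref{lem:day}(ii) this yields
$$
\|\iota(\zeta)\rho_i-t\,\alpha_U(\rho_i)\,\iota(\zeta)\|_1\longrightarrow0.
$$
Lemma~\ref{lem:PS}, with $\sigma_i=t\,\alpha_U(\rho_i)$, shows that $\|\iota(\zeta)\xi_i-\alpha_U(\xi_i)\,\iota(t^{1/2}\zeta)\|_2\to0$. By Claim 1 we may replace $t^{1/2}\zeta$ here by $T^{1/2}\zeta$.
\end{proof}

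Let $\HH$ be the Hilbert space ultrapower of $H$ along an ultrafilter that contains the tails of our net. We let $\B(H)$ act on $\HH$ diagonally.

\begin{prop}\label{prop:subspace}
There is a non-zero closed $\Cr$-invariant subspace $\KK\subseteq\HH$ such that
\begin{equation}\label{eq:relation}
R(\iota(\zeta_k))\,\xi=\sum_j\lambda(u_{jk})^*\,L\big(\iota((T_U^{1/2}\zeta)_j)\big)\,\xi
\end{equation}
for all $\xi\in\KK$, all corepresentations $U$, all $\zeta\in\LL_U$ and all $k$.
\end{prop}

\begin{proof}
For $f,g\in\li^n$ the map $\xi\mapsto D_U(\xi;g,f)$ is a bounded operator $H\to H^n$. Its $j$-th component is $\sum_kR(g_k)\lambda(u_{jk})-L(f_j)$. So it acts on $\HH$. For $a=\xi\in H$ the formulas \eqref{eq:twist} and \eqref{eq:conj2} are identities between bounded operators, and hence they hold for $\xi\in\HH$ too. We put
$$
\KK:=\big\{\xi\in\HH: D_U\big(\xi;\iota(T_U^{1/2}\zeta),\iota(\zeta)\big)=0\text{ for all }U\text{ and all }\zeta\in\LL_U\big\}.
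$$
This is a closed subspace. By Lemma~\ref{lem:half} it contains the unit vector defined by $(\xi_i)$.

Let $\xi\in\KK$ and $\zeta\in\LL_U$, and put $f:=\iota(\zeta)$ and $g:=\iota(T_U^{1/2}\zeta)$. Let $V$ be a corepresentation and $W=\overline V\otimes U\otimes V$. By Lemma~\ref{lem:conjugation}, $\zeta^V\in\LL_W$, $f^V=\iota(\zeta^V)$ and $g^V=\iota(T_W^{1/2}\zeta^V)$. Hence $D_W(\xi;g^V,f^V)=0$, and \eqref{eq:conj2} gives $D_U(\lambda(v_{pq})\xi;g,f)=0$. Thus $\lambda(v_{pq})\xi\in\KK$, and $\KK$ is invariant.

Finally, we apply the defining relation of $\KK$ to the loop $T_U^{1/2}\zeta$. In view of \eqref{eq:twist} it says that
$$
\sum_k\lambda(u_{jk})R(\iota(\zeta_k))\,\xi=L\big(\iota((T_U^{1/2}\zeta)_j)\big)\,\xi,\qquad\xi\in\KK.
$$
Since $\lambda(U)$ is unitary, this is equivalent to \eqref{eq:relation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
Let $\Theta:\B(H)\to\B(\KK)$ be the compression of the diagonal action to $\KK$. As $\KK$ reduces $\Cr$, the restriction of $\Theta$ to $\Cr$ is a representation, and $\Theta$ is a $\Gamma$-map for the adjoint actions.

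Since $\Cr$ is simple, this representation is faithful. So $\Theta(b)\mapsto h(b)1$ is a well defined $\Gamma$-map $\Theta(\Cr)\to F$. We extend it to a $\Gamma$-map $\Psi:\B(\KK)\to F$. Then $\Phi:=\Psi\circ\Theta$ is a $\Gamma$-map $\B(H)\to F$ which agrees with $h(\cdot)1$ on $\Cr$.

Let $U$ be non-trivial and irreducible, and let $\zeta\in\LL_U$. By \eqref{eq:relation} and Lemma~\ref{lem:domain}, applied with $\kappa=L\circ\iota$,
\begin{align*}
\Phi\big(R(\iota(\zeta_k))\big)&=\sum_j\Phi\Big(\lambda(u_{jk})^*L\big(\iota((T_U^{1/2}\zeta)_j)\big)\Big)\\
&=\sum_jh(u_{jk}^*)\,(T_U^{1/2}\zeta)_j=0.
\end{align*}
The map $R$ is unital and positive. Hence $\omega\circ\Phi\circ R\circ\iota$ is a free state on $F$.
\end{proof}

\begin{rem}\label{rem:unimodular}
Besides the relations \eqref{eq:unitary} and the trace $\Tr$, the proof uses invariance of $h$ under the adjoint action. This fails when $\Gamma$ is not unimodular. We do not know whether Theorem~\ref{thm:necessary} holds in that case.
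\end{rem}

\section{Applications and examples}\label{sec:applications}

\subsection{Simple crossed products}

Let $\Gamma'$ be the discrete quantum group given by the $*$-algebra $\OO$ with the flipped comultiplication. By \eqref{eq:unitary}, its corepresentations are the transposes of those of $\Gamma$. It has the same antipode and Haar state as $\Gamma$. So it is unimodular and $C^*_r(\Gamma')=\Cr$. The algebra $\ell^\infty(\Gamma')$ is the opposite of $\li$, with the same $\OO$-module structure. The second formula in \eqref{eq:LR} therefore says that $R:\ell^\infty(\Gamma')\to\B(H)$ is a $\Gamma'$-map for the adjoint action of $\Gamma'$. We denote the Furstenberg boundary of $\Gamma'$ by $F'$.

\begin{thm}\label{thm:crossed}
Suppose that $\Cr$ is simple, and let $A$ be a $\Gamma$-algebra.
\begin{itemize}
\item[(i)] If $J$ is a proper ideal in $A\rtimes_r\Gamma$, then $\overline{E(J)}$ is a proper invariant ideal in $A$. In particular, $A\rtimes_r\Gamma$ is simple if the action is minimal.
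\item[(ii)] Every tracial state $\tau$ on $A\rtimes_r\Gamma$ satisfies $\tau=\tau\circ E$.
\end{itemize}
\end{thm}

\begin{proof}
Theorem~\ref{thm:necessary}, applied to $\Gamma'$, gives a free state $\nu$ on $F'$. We equip $A\rtimes_r\Gamma\subseteq\B(H\otimes K)$ with the adjoint action of $\Gamma'$. We claim that
\begin{equation}\label{eq:factor}
\nu\circ\Phi=\nu\circ\Phi\circ E\qquad\text{for every $\Gamma'$-map }\Phi:A\rtimes_r\Gamma\to F'.
\end{equation}

Extend $\Phi$ to a $\Gamma'$-map on $\B(H\otimes K)$. A Poisson transform followed by $R(\cdot)\otimes1$ gives a $\Gamma'$-map $\kappa:F'\to\B(H\otimes K)$. Its range commutes with $A$, see Subsection~\ref{sub:crossed}. Let $a\in A$, let $W$ be a non-trivial irreducible corepresentation of $\Gamma'$, and put $X:=(1\otimes a)\lambda(W)$. Equivariance of $\kappa$ gives
$$
\kappa(\alpha_W(b))\,X=X\,(1\otimes\kappa(b)),\qquad b\in F'.
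$$
By Lemma~\ref{lem:domain}, the columns of $\Phi(X)$ are loops in $F'$ with label $W$. Hence $\nu(\Phi(a\lambda(w_{jk})))=0$ for all $j,k$. The elements $a\lambda(w_{jk})$ span, together with $A$, a dense subspace of $A\rtimes_r\Gamma$. This proves \eqref{eq:factor}.

(i). Since $E$ is an equivariant conditional expectation, $\overline{E(J)}$ is an invariant ideal. There is a $\Gamma'$-map from $(A\rtimes_r\Gamma)/J$ to $F'$, and we let $\Phi$ be its composition with the quotient map. By \eqref{eq:factor} the state $\nu\circ\Phi$ vanishes on $E(J)$, so $\overline{E(J)}\ne A$. If the action is minimal, then $E(J)=0$, and $J=0$ because $E$ is faithful.

(ii). Apply \eqref{eq:factor} to the $\Gamma'$-map $\tau(\cdot)1$.
\end{proof}

\begin{prop}\label{prop:71}
If $F\rtimes_r\Gamma$ is simple, then $\Cr$ is simple.
\end{prop}

\begin{proof}
Let $J$ be a proper ideal in $\Cr$. By injectivity there is a $\Gamma$-map $\Phi:F\rtimes_r\Gamma\to F$ that vanishes on $J$. The set
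$$
I:=\{b\in F\rtimes_r\Gamma:\Phi(b^*b)=0\}
$$
is a proper closed left ideal containing $J$. By Lemma~\ref{lem:domain} we have $IF\subseteq I$. For $b\in I$ and any corepresentation $U$,
$$
\sum_k\Phi\big(\lambda(u_{jk})\,b^*b\,\lambda(u_{jk})^*\big)=u_{jj}\act\Phi(b^*b)=0,
$$
so $b\lambda(u_{jk})^*\in I$. Hence $I$ is two-sided. Thus $I=0$ and $J=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Conditions (1)--(5) are equivalent by Theorem~\ref{thm:necessary}, Lemma~\ref{lem:23} and Propositions~\ref{prop:34} and~\ref{prop:451}. Theorem~\ref{thm:crossed} gives (1)$\Rightarrow$(6). We have (6)$\Rightarrow$(7) because $F$ is minimal, and (7)$\Rightarrow$(1) is Proposition~\ref{prop:71}.
\end{proof}

\begin{ex}
The duals of $U_N^+$ for $N\ge2$, of $O_N^+$ for $N\ge3$ and of $S_N^+$ for $N\ge8$ are unimodular and $C^*$-simple, see \cite{Banica,VV,Brannan}. So they act topologically freely on their Furstenberg boundaries, and all their minimal actions on unital $C^*$-algebras have simple reduced crossed products.
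\end{ex}

\subsection{Stationary states}

A normal state $\mu$ on $\li$ defines a ucp map $M_\mu$ on $\Cr$ by
$$
M_\mu(b):=(\mu\otimes\id)\big((\alpha_V(b))_{V\in\Irr}\big).
$$
It preserves $h$ and every ideal. If $\mu$ is evaluation at $x\in\PP$, then $M_\mu(b)=x\act b$. A state $\phi$ on $\Cr$ is \emph{$\mu$-stationary} if $\phi\circ M_\mu=\phi$. Hartman and Kalantar \cite{HK} characterized $C^*$-simple groups by unique stationarity. Given Theorem~\ref{thm:main}, their argument carries over.

\begin{cor}
Suppose that $\Irr$ is countable. Then $\Cr$ is simple if and only if there is a normal state $\mu$ on $\li$ for which $h$ is the only $\mu$-stationary state.
\end{cor}

\begin{proof}
Suppose that such a $\mu$ exists. By the Markov--Kakutani theorem every proper ideal is annihilated by a $\mu$-stationary state, that is by $h$. Hence it is zero.

Conversely, let $\Cr$ be simple. The semigroup $\PP$ acts on $\ker h$ by contractions. So by repeated use of the averaging property, finitely many elements of $\ker h$ can be made arbitrarily small by a single element of $\PP$. Let $(b_k)$ be dense in the unit ball of $\ker h$. We choose inductively $x_m\in\PP$ such that $\|x_mw\act b_k\|<1/m$ for all $k\le m$ and all words $w$ in $x_1,\dots,x_{m-1}$ of length at most $4^m$, including the empty word. Put $\mu(a):=\sum_{m\ge1}2^{-m}a(x_m)$.

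Let $k\le n$, and expand $M_\mu^{4^n}(b_k)$ as a convex combination of the elements $w\act b_k$, where $w$ runs over the words of length $4^n$. The words with no letter $x_m$, $m\ge n$, have total weight $(1-2^{1-n})^{4^n}$, which tends to zero. For any other word, looking at the rightmost such letter shows that $\|w\act b_k\|<1/n$. Hence $M_\mu^{4^n}(b_k)\to0$ for every $k$. So every $\mu$-stationary state vanishes on $\ker h$, and therefore equals $h$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} B. Anderson-Sackaney and R. Vergnioux, \emph{$C^*$-simplicity and boundary actions of discrete quantum groups}, preprint.

\bibitem{Banica} T. Banica, \emph{Le groupe quantique compact libre $U(n)$}, Comm. Math. Phys. \textbf{190} (1997), 143--172.

\bibitem{Brannan} M. Brannan, \emph{Reduced operator algebras of trace-preserving quantum automorphism groups}, Doc. Math. \textbf{18} (2013), 1349--1402.

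\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{BK} R. S. Bryder and M. Kennedy, \emph{Reduced twisted crossed products over $C^*$-simple groups}, Int. Math. Res. Not. IMRN (2018), 1638--1655.

\bibitem{Day} M. M. Day, \emph{Amenable semigroups}, Illinois J. Math. \textbf{1} (1957), 509--544.

\bibitem{Haagerup} U. Haagerup, \emph{A new look at $C^*$-simplicity and the unique trace property of a group}, in: Operator Algebras and Applications, The Abel Symposium 2015, Abel Symp. \textbf{12}, Springer.

\bibitem{Hamana} M. Hamana, \emph{Injective envelopes of $C^*$-dynamical systems}, Tohoku Math. J. \textbf{37} (1985), 463--487.

\bibitem{HS} P. de la Harpe and G. Skandalis, \emph{Powers' property and simple $C^*$-algebras}, Math. Ann. \textbf{273} (1986), 241--250.

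\bibitem{HK} Y. Hartman and M. Kalantar, \emph{Stationary $C^*$-dynamical systems}, J. Eur. Math. Soc. \textbf{25} (2023), 1783--1821.

\bibitem{KKSV} M. Kalantar, P. Kasprzak, A. Skalski and R. Vergnioux, \emph{Noncommutative Furstenberg boundary}, Anal. PDE \textbf{15} (2022), 795--842.

\bibitem{KK} M. Kalantar and M. Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{Kennedy} M. Kennedy, \emph{An intrinsic characterization of $C^*$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1105--1119.

\bibitem{NT} S. Neshveyev and L. Tuset, \emph{Compact Quantum Groups and Their Representation Categories}, Cours Sp\'ecialis\'es \textbf{20}, Soc. Math. France, Paris, 2013.

\bibitem{NY} S. Neshveyev and M. Yamashita, \emph{Categorical duality for Yetter--Drinfeld algebras}, Doc. Math. \textbf{19} (2014), 1105--1139.

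\bibitem{Powers} R. T. Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. \textbf{42} (1975), 151--156.

\bibitem{PS} R. T. Powers and E. St{\o}rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. \textbf{16} (1970), 1--33.

\bibitem{Ruan} Z.-J. Ruan, \emph{Amenability of Hopf von Neumann algebras and Kac algebras}, J. Funct. Anal. \textbf{139} (1996), 466--499.

\bibitem{VV} S. Vaes and R. Vergnioux, \emph{The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. \textbf{140} (2007), 35--84.

\end{thebibliography}

\end{document}
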